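\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\AG}{A_\Gamma}
\newcommand{\UG}{U(A_\Gamma)}
\newcommand{\Sal}{\mathbb S}
\newcommand{\WP}{\mathcal P}
\newcommand{\WQ}{\mathcal Q}
\newcommand{\WR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\inv}{^{-1}}
\newcommand{\GW}{$\Gamma$W}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{definition}[prop]{Definition}

\title{Principal rank and the dimension of automorphism groups of RAAGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

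\begin{document}

\begin{abstract}
We prove that for every right-angled Artin group $\AG$, the virtual cohomological dimension of the untwisted outer automorphism group $\UG$ equals its principal rank, as Millard and Vogtmann suggested. We give a closed formula for this number, and we collapse the spine of untwisted outer space equivariantly onto a subcomplex of exactly this dimension. We deduce a closed formula for the virtual cohomological dimension of $Out(\AG)$. We also show that this group, and each of its relative versions, has a nilpotent subgroup whose Hirsch length is the virtual cohomological dimension, proving a conjecture of Day, Sale and Wade.
\end{abstract}

\maketitle

\section{Introduction}

Right-angled Artin groups (RAAGs) range from free groups to free abelian groups, so their outer automorphism groups range from $Out(F_n)$ to $GL(n,\Z)$. At both ends of this range the virtual cohomological dimension ($\vcd$) is accounted for by a nilpotent subgroup. In this paper we show that the same is true for every RAAG, and we compute the dimension. Most of the work concerns the untwisted subgroup, which we describe first.

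The RAAG $\AG$ has a generator for each vertex of a finite simplicial graph $\Gamma$, and adjacent generators commute. Laurence \cite{Lau} and Servatius \cite{Ser} showed that $Out(\AG)$ is generated by inversions, graph automorphisms, partial conjugations and transvections $v\mapsto vw$. A transvection is a {\em twist} if $v$ and $w$ commute. The generators that are not twists generate the {\em untwisted subgroup} $\UG$.

When $\AG$ is free, $\UG$ is all of $Out(F_n)$. Culler and Vogtmann \cite{CuVo} found its $\vcd$ by matching the dimension $2n-3$ of the spine of Outer space with the rank of a free abelian subgroup. For general $\Gamma$, Charney, Stambaugh and Vogtmann \cite{CSV} built a contractible spine $K_\Gamma$ on which $\UG$ acts properly and cocompactly. Its dimension is the largest size $M(V)$ of a compatible collection of $\Gamma$-Whitehead partitions. Millard and Vogtmann \cite{MV} constructed a free abelian subgroup whose rank is the {\em principal rank} $M(L)$, the largest size of such a collection based at vertices with maximal links. Thus
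\[M(L)\leq \vcd(\UG)\leq M(V).\]
They gave a condition on $\Gamma$ under which the two bounds agree, and examples in which they do not. They proposed as a plausible conjecture that the lower bound is always the right one.

Two later papers bear on this conjecture. Corrigan \cite{Cor} proved it for graphs satisfying two conditions, called {\em spiky} and {\em barbed}, by retracting $K_\Gamma$ onto a complex of dimension $M(L)$. He showed that $M(V)-M(L)$ can be arbitrarily large, and asked about the general case. Day, Sale and Wade \cite{DSW} gave a recursive algorithm which computes the $\vcd$ of $\UG$ or $Out(\AG)$ for any given graph. It does not compare the answer with $M(L)$, or produce a complex of that dimension with a proper action.

We prove the conjecture for all graphs. Theorem~\ref{main} states that
\[\vcd(\UG)=M(L)=d(\Gamma),\]
where $d(\Gamma)$ is an explicit sum over the intersections of links in $\Gamma$ (Definition~\ref{formula}). This dimension is realized geometrically: by Theorem~\ref{collapse}, $K_\Gamma$ always has a $\UG$-equivariant deformation retraction onto a subcomplex of dimension $M(L)$.

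The upper bound comes from a count. We show that a compatible collection can have more than $d(\Gamma)$ elements only if it contains partitions of a special kind, determined up to a harmless ambiguity by partitions with larger links. These give directions in which $K_\Gamma$ can be collapsed. The idea of collapsing along partitions that are pressed against others comes from the {\em sandwiched} partitions of \cite{MV} and the {\em hugged} partitions of \cite{Cor}. The summands of $d(\Gamma)$, and the use of largest cliques in the lower bound, are modelled on the treatment of free products in \cite[Theorem A]{DSW}.

Twists contribute to the dimension in the simplest possible way. Let $t(\Gamma)$ be the number of edges of $\Gamma$ for which the star of one endpoint contains the star of the other. Theorem~\ref{full} states that
\[\vcd(Out(\AG))=d(\Gamma)+t(\Gamma),\]
and that this is the Hirsch length of a nilpotent subgroup. Day, Sale and Wade asked for a closed formula, and conjectured that every relative outer automorphism group of a RAAG has a polycyclic subgroup whose Hirsch length is its $\vcd$. We deduce their conjecture in Corollary~\ref{relative}. For trees the formula was found earlier by Bux, Charney and Vogtmann \cite{BCV}. We do not address the question, also raised in \cite{MV}, of which non-abelian solvable groups occur in $\UG$.

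Section~\ref{basics} fixes notation and defines $d(\Gamma)$, and Section~\ref{review} recalls partitions and the spine. In Section~\ref{abelian} we construct $d(\Gamma)$ compatible principal partitions and the corresponding abelian subgroup. Section~\ref{counting} bounds the size of an arbitrary compatible collection, and Section~\ref{reduction} uses the bound to collapse $K_\Gamma$. In Section~\ref{VCD} we draw the conclusions for $\UG$, $Out(\AG)$ and the relative groups. Section~\ref{examples} evaluates the formula in some examples.

\section{Right-angled Artin groups and their automorphisms}\label{basics}

Let $\Gamma$ be a finite simplicial graph with vertex set $V\neq\emptyset$. The {\em link} $lk(v)$ is the set of vertices adjacent to $v$, and the {\em star} is $st(v)=lk(v)\cup\{v\}$. A vertex is {\em central} if its star is $V$. It is {\em principal} if its link is not properly contained in another link, and $L$ denotes the set of principal vertices.

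For $W\subseteq V$ we write $A_W$ for the {\em special subgroup} generated by $W$, and $\omega(W)$ for the largest size of a clique in $W$. We put $W^\pm=W\cup W\inv$. Elements of $V^\pm$ are {\em letters}, and a letter has the same link and the same neighbours as its vertex. We say that a vertex lies in a set of letters if both of its letters do.

\subsection{Intersections of links}

Let $\cS$ be the set of all intersections of one or more links. Its maximal elements are the links of principal vertices. For $S\in\cS$ put
\[S^\perp=\{v\in V: S\subseteq lk(v)\}.\]
This set is non-empty and disjoint from $S$.

\begin{definition}
Let $S\in\cS$. The {\em $S$-blocks} are the sets $C^\pm$, for $C$ a component of $\Gamma-S$ with at least two vertices, and the sets $\{u\}$ and $\{u\inv\}$, for $u$ an isolated vertex of $\Gamma-S$. An $S$-block is {\em inner} if it contains a letter of $S^\perp$. An inner $S$-block with more than one letter is a {\em hub} of $S$.

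The {\em type} of an $S$-block $B$ is the smallest element of $\cS$ containing every vertex outside $B$ that is adjacent to $B$.
\end{definition}

The $lk(m)$-blocks are the $m$-inseparable sets of \cite{MV}. The type of an $S$-block $B$ is a subset $S'$ of $S$ which depends only on $B$, and $B$ is also an $S'$-block. Inner $S$-blocks have type $S$.

If $lk(w)=S$ then $\{w\}$ and $\{w\inv\}$ are inner $S$-blocks. If $lk(w)\supsetneq S$ then $w$ lies in a hub of $S$, and all vertices with the same link as $w$ lie in that hub. In particular $S$ has a hub if and only if it is not maximal.

\begin{lem}\label{blocks} Let $S\in\cS$ and $w\in V$.
\begin{enumerate}
\item If $w\in S^\perp$, then every $S$-block, other than a hub containing $w$, is an $lk(w)$-block.
\item If $w\notin S^\perp$, then $(S^\perp\setminus lk(w))^\pm$ is contained in a single $lk(w)$-block.
\end{enumerate}
\end{lem}

\begin{proof} In (1), the set $lk(w)\setminus S$ lies in the component of $\Gamma-S$ containing $w$, so deleting it does not affect the other components. In (2), any vertex of $S\setminus lk(w)$ is adjacent to all of $S^\perp$.
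\end{proof}

\begin{definition}\label{formula} For $S\in\cS$ let $k(S)$ be the number of blocks of type $S$, and put
\[b(S)=\bigl(k(S)-2\bigr)\,\omega(S^\perp)+\sum_{C\text{ a hub of }S}\omega(C\cap S^\perp).\]
Let $p$ be the number of maximal elements of $\cS$ and $z$ the number of central vertices. Define
\[d(\Gamma)=\sum_{S\in\cS}b(S)-p+z.\]
\end{definition}

For each $S\in\cS$ we fix an inner block $C_S$, called the {\em root}. If $S$ is maximal the choice is arbitrary. In this case $\omega(S^\perp)=1$ and
\begin{equation}\label{bmax}
b(S)=k(S)-2.
\end{equation}
Otherwise we take $C_S$ to be a hub with $\omega(C_S\cap S^\perp)=\omega(S^\perp)$, so that
\begin{equation}\label{bnonmax}
b(S)=\bigl(k(S)-1\bigr)\,\omega(S^\perp)+\sum_{\text{hubs }C\neq C_S}\omega(C\cap S^\perp).
\end{equation}
A total order on the set of all blocks is {\em admissible} if blocks whose types have more elements come earlier, and each root precedes the other blocks of its type.

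\subsection{The untwisted subgroup}

An {\em inversion} inverts one generator. A {\em partial conjugation} conjugates a union of components of $\Gamma-st(m)$ by $m$. If $v\neq w$ and $lk(v)\subseteq st(w)$, there are {\em transvections} $v\mapsto vw$ and $v\mapsto wv$. These are {\em folds} if $v$ and $w$ are not adjacent. If they are adjacent, the two maps coincide and give the {\em twist} $\tau_{vw}$. In each case the remaining generators are fixed.

These elements generate a finite-index subgroup $Out^0(\AG)$ of $Out(\AG)$. The inversions, partial conjugations and folds generate a subgroup $U^0=U^0(\AG)$. Adding the graph automorphisms, which normalize $U^0$, gives $\UG$. All these groups are virtually torsion-free \cite{ChVo}.

An outer automorphism {\em preserves} $A_W$ if it sends $A_W$ to a conjugate of itself. The next lemma is standard; compare \cite[Lemma 2.2]{DW}.

\begin{lem}\label{invariant} The group $U^0$ preserves $A_{S^\perp}$ for every $S\in\cS$. No twist preserves all of these subgroups.
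\end{lem}

\begin{proof} If a fold multiplies $v\in S^\perp$ by $w$, then $w\in S^\perp$. A partial conjugation by $m\in S^\perp$ maps $A_{S^\perp}$ to itself. By Lemma~\ref{blocks}(2), one by $m\notin S^\perp$ acts on $A_{S^\perp}$ trivially or as conjugation by $m$. Finally, $lk(v)^\perp$ contains $v$ but no neighbour $w$ of $v$, so the abelianization shows that $\tau_{vw}$ does not preserve $A_{lk(v)^\perp}$.
\end{proof}

\section{$\Gamma$-Whitehead partitions and the spine}\label{review}

\subsection{Partitions}

A {\em partition $\WP$ with link $S$} is a division of $V^\pm\setminus S^\pm$ into two {\em sides} $P$ and $P^*$, each a union of $S$-blocks, which separates $m$ from $m\inv$ for some vertex $m$ with $lk(m)=S$. Any such $m$ is a {\em base} of $\WP$. We say that $\WP$ {\em splits} a vertex $v$ if it separates $v$ from $v\inv$; this forces $lk(v)\subseteq S$.

A partition is {\em trivial} if one side is a single letter. Each letter gives a trivial partition, and two letters give the same one only when they are the letters of a central vertex. So there are $2|V|-z$ trivial partitions. The non-trivial partitions are the {\em $\Gamma$-Whitehead partitions}, or {\em \GW-partitions}.

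Two partitions are {\em adjacent} if their bases are adjacent. They are {\em compatible} if they are adjacent, or if a side of one is disjoint from a side of the other. A trivial partition is compatible with every partition. For a compatible collection $\Pi$ of \GW-partitions, we write $\widehat\Pi$ for $\Pi$ together with all trivial partitions.

A partition is {\em principal} if its bases are principal. The {\em principal rank} $M(L)$ is the largest size of a compatible collection of principal \GW-partitions. Our notion of compatibility is called weak compatibility in \cite{MV}. It is the notion that defines $K_\Gamma$, and it gives the same value of $M(L)$ as the stronger one used there \cite[Remark 3.8 and Lemma 4.19]{MV}.

Part (1) of the next lemma is \cite[Lemma 3.4]{CSV}, extended to trivial partitions.

\begin{lem}\label{nest} Let $\WP$ and $\WQ$ be compatible partitions.
\begin{enumerate}
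\item If they are not adjacent and $P\cap Q=\emptyset$, then $P\subseteq Q^*$ and $Q\subseteq P^*$.
\item If a base of $\WP$ lies in $Q^*$, then $Q$ is contained in a side of $\WP$.
\end{enumerate}
\end{lem}

\begin{proof} (1) Let $n\in Q$ be a letter of a base of $\WQ$. Then $n\in P^*$. Every neighbour of $n$ outside the link of $\WP$ is in the same block as $n$, so is not in $P$. Hence $P$ misses the link of $\WQ$, and $P\subseteq Q^*$. The other inclusion is symmetric.

(2) The partitions are not adjacent, and $Q^*$ meets both sides of $\WP$. So $Q$ misses one of these sides, and (1) applies.
\end{proof}

\subsection{The spine $K_\Gamma$}

A compatible collection $\Pi$ of \GW-partitions determines a non-positively curved cube complex $\Sal^\Pi$, with $\Sal^\emptyset=\Sal$ the Salvetti complex of $\AG$. It has one embedded two-sided hyperplane for each element of $V\sqcup\Pi$. Collapsing the hyperplane of $\WP$ gives $\Sal^{\Pi\setminus\{\WP\}}$, and these collapses identify $\pi_1(\Sal^\Pi)$ with $\AG$ up to conjugation. The spine $K_\Gamma$ is the geometric realization of a poset. Its elements are isomorphism classes of such complexes with untwisted markings, and it is ordered by hyperplane collapse. We use the following facts from \cite{CSV}, summarized in \cite[Section 3.2]{MV}.

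\begin{thm}[Charney--Stambaugh--Vogtmann]\label{spine} The complex $K_\Gamma$ is contractible, and $\UG$ acts on it properly and cocompactly by changing markings. The map $\Pi\mapsto\Sal^\Pi$ identifies the compatible collections of \GW-partitions, ordered by inclusion, with the vertices $X\geq\Sal$. Every vertex is a translate of one of these.
\end{thm}

\section{Free abelian subgroups of $\UG$}\label{abelian}

In this section we construct $d(\Gamma)$ compatible principal \GW-partitions. Fix an admissible order on the blocks, and a set $L_0\subseteq L$ containing exactly one vertex with each maximal link. If $m,n\in L_0$ are distinct and not adjacent, then $lk(n)\not\subseteq lk(m)$, so $n$ and $n\inv$ are in the same $lk(m)$-block.

\subsection{A large principal collection}

\begin{lem} If $C$ is a hub of $S$, then $C\cap S^\perp$ contains a clique $\kappa_C\subseteq L_0$ of size $\omega(C\cap S^\perp)$.
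\end{lem}

\begin{proof} Take a largest clique, and replace each of its vertices $v$ by some $m\in L_0$ with $lk(m)\supseteq lk(v)$. Adjacent vertices are replaced by adjacent vertices. We have $m\in S^\perp$, and $m\in C$ because $v$ has a neighbour in $C$.
\end{proof}

Let $m\in L_0$, and let $B$ be an $lk(m)$-block other than $\{m\}$ and $\{m\inv\}$. Let $S$ be its type, so $m\in S^\perp$. Define a clique
\[\kappa(B,m)=\begin{cases}
\{m\}&\text{if $S$ is maximal,}\\
\kappa_{C_S}&\text{if $S$ is not maximal and $B\neq C_S$,}\\
\kappa_C&\text{if $S$ is not maximal, $B=C_S$, and $C$ is the hub of $S$ containing $m$.}
\end{cases}\]
Call $B$ {\em free} for $m$ if $m\in\kappa(B,m)$. By \eqref{bmax}, \eqref{bnonmax} and Lemma~\ref{blocks}(1), there are exactly $b(S)$ pairs $(B,m)$ in which $B$ has type $S$ and is free for $m$.

Suppose $B$ is not free for $m$, and put $\kappa=\kappa(B,m)$. The clique $\kappa$ cannot be enlarged in $S^\perp$, so $\kappa\setminus lk(m)$ is non-empty. It lies in a single $lk(m)$-block $B'$, which does not contain $m$. We claim that $B'$ precedes $B$. The type of $B'$ contains $S$, so we may assume that it equals $S$. Then $B'$ is the hub of $S$ containing $\kappa$. Since $m\notin B'$ we are in the second case of the definition, so $B'=C_S\neq B$, proving the claim.

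We can therefore define recursively
\[\pi_m(B)=B\ \text{ if $B$ is free for $m$,}\qquad \pi_m(B)=\pi_m(B')\ \text{ otherwise.}\]
We regard $\pi_m$ as a function on $V^\pm\setminus st(m)^\pm$ which is constant on $lk(m)$-blocks. If it takes $r_m$ values, then $\sum_m r_m=\sum_S b(S)$. We have $r_m=0$ exactly when $m$ is central, and all central vertices are in $L_0$. Hence
\begin{equation}\label{rank}
\sum_{m\in L_0}\max(r_m-1,0)=d(\Gamma).
\end{equation}

\begin{lem}\label{consistent} Let $m,n\in L_0$ be distinct and not adjacent, and let $x$ be a letter outside $st(m)^\pm\cup st(n)^\pm$. Then $\pi_m(x)=\pi_m(n)$ or $\pi_n(x)=\pi_n(m)$.
\end{lem}

\begin{proof} We induct on the position of the $lk(m)$-block $B$ containing $x$. If $B$ meets $st(n)$ then it contains $n$, and we are done. We are also done if the $lk(n)$-block of $x$ meets $st(m)$. Otherwise each of these two blocks is contained in the other, so both equal $B$. The type $S$ of $B$ is contained in $lk(m)\cap lk(n)$, so it is not maximal.

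Suppose first that $B=C_S$ and that $m$ and $n$ lie in different hubs of $S$. The hub $C$ containing $n$ is an $lk(m)$-block, and $\kappa(C,m)=\kappa_{C_S}\subseteq B$. Hence $\pi_m(n)=\pi_m(B)$.

In all other cases $\kappa(B,m)=\kappa(B,n)$; call this clique $\kappa$. If $m\in\kappa$ then $n\notin\kappa$, and $\pi_n(B)=\pi_n(m)$ by definition. The case $n\in\kappa$ is symmetric. If neither vertex is in $\kappa$, choose $y\in\kappa\setminus lk(m)$, so that $\pi_m(B)=\pi_m(y)$. If $y$ is adjacent to $n$, this value is $\pi_m(n)$. If not, then also $\pi_n(B)=\pi_n(y)$. The $lk(m)$-block of $y$ precedes $B$, so the inductive hypothesis for $y$ finishes the proof.
\end{proof}

\begin{prop}\label{lower} We have $M(L)\geq d(\Gamma)$.
\end{prop}

\begin{proof} For each $m\in L_0$, list the values of $\pi_m$ in some order. For $1\leq j<r_m$, the letter $m$ and the preimages of the first $j$ values form a side of a \GW-partition based at $m$. By \eqref{rank} this gives $d(\Gamma)$ distinct partitions.

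Those with the same base are nested, and those with adjacent bases are compatible by definition. Suppose $\WP$ and $\WQ$ have distinct non-adjacent bases $m$ and $n$. Let $P$ be the side not containing $n$, and $Q$ the side not containing $m$. A letter in $P\cap Q$ would contradict Lemma~\ref{consistent}, so $\WP$ and $\WQ$ are compatible.
\end{proof}

\subsection{The corresponding subgroup}

Proposition~\ref{lower} and \cite[Theorem 4.25]{MV} already give a free abelian subgroup of rank $d(\Gamma)$. We will need such a subgroup explicitly, so we give a direct argument.

Let $m\in L_0$, and let $a\colon V^\pm\setminus st(m)^\pm\to\Z$ be constant on $lk(m)$-blocks. Define $\phi_{m,a}$ to fix $st(m)$ and to send
\[v\mapsto m^{a(v\inv)}\,v\,m^{-a(v)}\qquad (v\notin st(m)).\]
This is a product of folds and partial conjugations. It is inner if $a$ is constant, and it is a $\Gamma$-Whitehead automorphism if $a$ takes the values $0$ and $1$. Let $D_m\leq U^0$ consist of the classes of those $\phi_{m,a}$ for which $a$ factors through $\pi_m$. Let $D$ be the group generated by all the $D_m$.

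\begin{prop}\label{subgroup} The group $D$ is free abelian of rank $d(\Gamma)$.
\end{prop}

\begin{proof} If $m$ and $n$ are equal or adjacent, then $\phi_{m,a}$ and $\phi_{n,a'}$ commute. Otherwise subtract constants so that $a(n)=a'(m)=0$. Both automorphisms then fix $m$ and $n$. By Lemma~\ref{consistent}, $a$ and $a'$ are never both non-zero at the same letter, so the automorphisms commute. Thus $D$ is abelian.

By \eqref{rank}, it remains to show that if $\Phi=\prod_m\phi_{m,a_m}$ is conjugation by some $g$, then each $a_m$ is constant. Extend $a_m$ by zero to $st(m)^\pm$. Each factor fixes the images of the vertices of $L_0$ in the abelianization. So on the abelianization $\Phi$ sends $v$ to $v+\sum_m(a_m(v\inv)-a_m(v))m$. Hence $a_m(v)=a_m(v\inv)$ for all $m$ and $v$.

Modulo the third term of the lower central series, it follows that
\[\prod_m[m,v]^{a_m(v)}=\Phi(v)v\inv=\prod_{x\in V}[x,v]^{g_x},\]
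where $g_x$ is the exponent sum of $x$ in $g$. For $v\notin st(m)$, killing all generators except $m$ and $v$ gives $a_m(v)=g_m$.
\end{proof}

\section{Counting compatible partitions}\label{counting}

Throughout this section $\Pi$ is a compatible collection of \GW-partitions. We will bound $|\Pi|$ by $d(\Gamma)$ plus an error term.

\subsection{Traces and stems}

\begin{definition} The {\em far side} of a partition with link $S$ is the side not containing the root $C_S$. Its {\em trace} is the set of inner $S$-blocks in the far side. The {\em $S$-traces} of $\Pi$ are the traces of the members of $\widehat\Pi$ with link $S$.

Let $C\neq C_S$ be a hub of $S$. Its {\em stem} $\Sigma_C$ consists of $C$ and all other inner $S$-blocks that are separated from $C_S$ by a member of $\Pi$ based in $C\cap S^\perp$. Let $s(\Pi)$ be the number of pairs consisting of some $S\in\cS$ and an $S$-trace which is a stem.
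\end{definition}

Stems are well defined by Lemma~\ref{blocks}(1). A trace always contains a block consisting of one letter of a base. The trace of a trivial partition is never a stem, because when $C_S$ is a hub the far side of such a partition is a single letter.

\begin{lem}\label{laminar} Fix $S$. Any two sets which are $S$-traces or stems of hubs of $S$ are nested or disjoint. Moreover, let $C$ and $C'$ be distinct hubs other than $C_S$.
\begin{enumerate}
\item An $S$-trace that contains $C$ contains $\Sigma_C$.
\item If $C'\in\Sigma_C$, then $\Sigma_{C'}\subsetneq\Sigma_C$.
\end{enumerate}
\end{lem}

\begin{proof} The far sides of two compatible partitions with link $S$ are nested or disjoint, since the other two sides both contain $C_S$. This deals with two traces.

Let $\WQ\in\widehat\Pi$ have link $S$. By Lemma~\ref{nest}(2), its side not containing $C$ lies in a side of each $\WP\in\Pi$ based in $C$. If $C$ is in the trace of $\WQ$, this gives (1). If not, the trace is contained in $\Sigma_C$ or disjoint from it.

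Now let $\WP,\WR\in\Pi$ be based in $C\cap S^\perp$ and $C'\cap S^\perp$ respectively. Let $P$ be the side not containing $C'$, and $R$ the side not containing $C$. Each of $P^*$ and $R^*$ meets both sides of the other partition, so $P\cap R=\emptyset$. If $C'\in\Sigma_C$, then some such $P$ contains $C_S$. Every such $R$ then misses $C_S$, and its inner $S$-blocks lie in $P^*$. Hence $\Sigma_{C'}\subseteq\Sigma_C\setminus\{C\}$, which gives (2). If $C'\notin\Sigma_C$ and $C\notin\Sigma_{C'}$, then no $P$ or $R$ contains $C_S$, and the two stems are disjoint.
\end{proof}

For the rest of the section we use an admissible order in which the blocks of each type $S$ are listed as follows. First comes the root, then the other hubs in order of decreasing $|\Sigma_C|$, then the remaining inner blocks, and then the blocks that are not inner. By Lemma~\ref{laminar}(2), $C$ is the first block of $\Sigma_C$.

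\subsection{Charging partitions to blocks}

\begin{definition} For a block $B$, let $\Lambda(B)$ be the set of links $S'$ such that
\begin{itemize}
\item $B$ is an $S'$-block but not an inner one, and
\item $B$ is separated from each earlier $S'$-block by some member of $\widehat\Pi$ with link $S'$.
\end{itemize}
\end{definition}

\begin{lem}\label{charge} The number of members of $\widehat\Pi$ with link $S$ is at most the number of $S$-traces plus the number of blocks $B$ with $S\in\Lambda(B)$.
\end{lem}

\begin{proof} The far sides with a given trace form a chain. For consecutive members $Q'\subsetneq Q$ of such a chain, let $B$ be the first $S$-block in $Q\setminus Q'$. It is not inner. Every earlier $S$-block lies in $Q'$ or in $Q^*$, so $S\in\Lambda(B)$.

It remains to see that the sets $Q\setminus Q'$ are pairwise disjoint. This is clear within one chain. If a far side $R\subseteq Q$ has smaller trace than $Q$, then it meets $Q'$ and cannot contain $Q'$. So $R\subseteq Q'$, which gives disjointness for different chains.
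\end{proof}

\begin{lem}\label{earlier} Let $B\neq C_S$ be an inner $S$-block, and suppose $lk(w)\in\Lambda(B)$. Then $w$ lies in a hub $C\neq B$ of $S$, and either $C=C_S$ or $B\in\Sigma_C$. In both cases $C$ precedes $B$.
\end{lem}

\begin{proof} The link of $w$ contains $S$, and differs from $S$ because $B$ is inner for $S$. So $w$ lies in a hub $C$, and $C\neq B$ because $B$ is an $lk(w)$-block. If $C\neq C_S$, then $C_S$ is an $lk(w)$-block preceding $B$. A partition with link $lk(w)$ separates these two blocks, so $B\in\Sigma_C$.
\end{proof}

\begin{lem}\label{clique} Let $B$ have type $S$, and let $S_1=lk(w_1)$ and $S_2=lk(w_2)$ be distinct elements of $\Lambda(B)$. Then $w_1$ and $w_2$ are adjacent, unless $B=C_S$ and they lie in different hubs of $S$.
\end{lem}

\begin{proof} Suppose that they are not adjacent and that we are not in the exceptional case. Let $\{i,j\}=\{1,2\}$, let $x$ be a letter with link $S_j$, and let $B'$ be the $S_i$-block containing $x$. We claim that $B'$ precedes $B$.

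The type of $B'$ contains $S$, so we may assume that it equals $S$. Then $B'$ is the inner $S$-block containing $x$, and it does not contain $w_i$. If $B$ is not inner for $S$, the claim follows from the choice of order. If $B$ is inner and $B\neq C_S$, it follows from Lemma~\ref{earlier} applied to $x$. If $B=C_S$, then $S_1$ and $S_2$ properly contain $S$, and by assumption $x$ and $w_i$ lie in the same hub. This is impossible since $w_i\notin B'$. The claim is proved.

We may assume $S_1\not\subseteq S_2$. By Lemma~\ref{blocks}(2), all letters with link $S_1$ lie in one $S_2$-block, which precedes $B$ by the claim. So some $\WQ\in\widehat\Pi$ with link $S_2$ has $B\subseteq Q$ and has all these letters in $Q^*$. By Lemma~\ref{nest}(2), $Q$ lies in a side of every member of $\widehat\Pi$ with link $S_1$. But $Q$ contains a letter $x$ with link $S_2$, and the $S_1$-block of $x$ precedes $B$ by the claim. This contradicts $S_1\in\Lambda(B)$.
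\end{proof}

Let $e(S)$ be the number of $S$-traces which have more than one element and are not stems.

\begin{lem}\label{unused} There are at least $e(S)$ inner $S$-blocks $B\neq C_S$ with $\Lambda(B)=\emptyset$, not counting the first inner $S$-block after $C_S$.
\end{lem}

\begin{proof} Consider the family consisting of the $S$-traces, the stems of hubs of $S$, and the one-element sets of inner $S$-blocks. Any two members are nested or disjoint. Let $\Theta$ be a trace counted by $e(S)$. Let $\Theta'$ be the largest member of the family that is properly contained in $\Theta$ and contains the first block of $\Theta$. Let $\beta(\Theta)$ be the first block of $\Theta\setminus\Theta'$. It is neither $C_S$ nor the first inner block after $C_S$.

The map $\beta$ is injective. Indeed, suppose $\Theta_1\subsetneq\Theta$ and $\beta(\Theta_1)=\beta(\Theta)$. Then $\Theta_1\not\subseteq\Theta'$, so by maximality of $\Theta'$ we have $\Theta_1\subseteq\Theta\setminus\Theta'$. This makes $\beta(\Theta_1)$ the first block of $\Theta_1$, which is false.

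Put $B=\beta(\Theta)$ and suppose $lk(w)\in\Lambda(B)$. Let $C$ be the hub given by Lemma~\ref{earlier}, and let $Q$ be a far side with trace $\Theta$. If $C\notin\Theta$, then by Lemma~\ref{nest}(2) no member of $\widehat\Pi$ with link $lk(w)$ separates two blocks of $Q$. In particular none separates $B$ from the first block of $\Theta$, a contradiction.

So $C\in\Theta$. Then $B\in\Sigma_C$, and $C\in\Theta'$ because $C$ precedes $B$. Thus $\Sigma_C$ meets $\Theta'$ and is not contained in it, so $\Theta'\subsetneq\Sigma_C$. But $\Sigma_C\subsetneq\Theta$, by Lemma~\ref{laminar}(1) and the assumption that $\Theta$ is not a stem. This contradicts the maximality of $\Theta'$.
\end{proof}

\begin{thm}\label{count} Every compatible collection $\Pi$ of \GW-partitions satisfies $|\Pi|\leq d(\Gamma)+s(\Pi)$.
\end{thm}

\begin{proof} We first show that for each $S\in\cS$,
\begin{equation}\label{local}
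e(S)+\sum_{B\text{ of type }S}|\Lambda(B)|\leq b(S).
\end{equation}
Suppose $S$ is maximal. Then $\Lambda(B)$ is empty for inner blocks and has at most one element for the others. By Lemma~\ref{unused} there are at least $e(S)+2$ inner blocks. So the left side is at most $k(S)-2=b(S)$.

Suppose $S$ is not maximal. By Lemma~\ref{clique}, $|\Lambda(B)|\leq\omega(S^\perp)$ for each $B\neq C_S$ of type $S$. By Lemma~\ref{unused}, at least $e(S)$ of these $k(S)-1$ sets are empty. The elements of $\Lambda(C_S)$ are links of vertices in the other hubs, and by Lemma~\ref{clique} a hub $C$ accounts for at most $\omega(C\cap S^\perp)$ of them. Since $\omega(S^\perp)\geq1$, \eqref{local} follows from \eqref{bnonmax}.

An $S$-trace with one element consists of a letter with link $S$ which is not the root. Over all $S$ there are at most $2|V|-p$ of these. Summing Lemma~\ref{charge} over all links and using \eqref{local} gives
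\[|\Pi|+2|V|-z=|\widehat\Pi|\leq 2|V|-p+s(\Pi)+\sum_S b(S).\qedhere\]
\end{proof}

\begin{cor}\label{principal} We have $M(L)=d(\Gamma)$.
\end{cor}

\begin{proof} A maximal link has no hubs, so $s(\Pi)=0$ if all members of $\Pi$ are principal. Now combine Theorem~\ref{count} with Proposition~\ref{lower}.
\end{proof}

\section{Reducing the dimension of $K_\Gamma$}\label{reduction}

Stems depend on the choice of roots and of a base Salvetti complex. To obtain an equivariant retraction, we will replace them by a notion that depends on neither.

\subsection{Parallel partitions}

Two partitions are {\em parallel} if they have the same link $S$ and the same trace. Equivalently, they have the same link and divide $(S^\perp)^\pm$ in the same way.

We detect this using crossing numbers, which were used in \cite{CSV} to prove that $K_\Gamma$ is contractible. For a hyperplane $H$ of a marked complex and $g\in\AG$, let $\ell_H(g)$ be the least number of times that an edge loop in the free homotopy class of $g$ crosses $H$. This is the translation length of $g$ on the tree dual to $H$, so it is unchanged when other hyperplanes are collapsed. Thus the hyperplanes of $\Sal^\Pi$ give functions $\ell_v$ $(v\in V)$ and $\ell_\WP$ $(\WP\in\Pi)$ which do not depend on $\Pi$. If $\WP$ is a trivial partition based at $v$, we put $\ell_\WP=\ell_v$.

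\begin{lem}\label{lengths} Let $\WP$ be a partition with link $S$.
\begin{enumerate}
\item $S$ is the largest $S'\in\cS$ such that $\ell_\WP$ takes an odd value on $A_{S'^\perp}$.
\item Let $\WQ$ also have link $S$. If $\WP$ and $\WQ$ are parallel, then $\ell_\WP=\ell_\WQ$ on $A_{S^\perp}$. Conversely, if $\ell_\WP=\ell_\WQ$ on $A_{S^\perp}$, then they are parallel or each is parallel to a trivial partition.
\end{enumerate}
\end{lem}

\begin{proof} Modulo $2$, $\ell_\WP$ is a homomorphism, and it is non-zero on a vertex exactly when $\WP$ splits that vertex. Every split vertex has link contained in $S$, and a base has link $S$. This proves (1).

Let $x_1\cdots x_r$ be a cyclically reduced word in the letters of $S^\perp$. We claim that
\begin{equation}\label{cross}
\ell_\WP(x_1\cdots x_r)=\#\{i\in\Z/r:\WP\text{ separates $x_i$ from }x_{i+1}\inv\}.
\end{equation}
If $\WP$ is trivial, both sides count the occurrences of its base. Otherwise $\Sal^{\{\WP\}}$ has one vertex for each side of $\WP$. They are joined by an edge dual to the hyperplane of $\WP$, and this hyperplane carries the subgroup $A_S$. The edge of a letter $x\notin S^\pm$ runs from the side containing $x\inv$ to the side containing $x$ (see \cite[Section 3.1]{CSV}). So the word is represented by a loop with the stated number of crossings. Between consecutive crossings the loop reads a non-trivial element of $A_{S^\perp}$, which is not in $A_S$. Hence it does not backtrack in the dual tree, and \eqref{cross} holds. This gives the first half of (2).

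For the converse, all vertices are taken in $S^\perp$. By \eqref{cross} with $r=1$, the two partitions split the same vertices. Choose a split vertex $u$, and let $P$ and $Q$ be the sides containing the letter $u$. If $v\neq u$ is split, then $\ell_\WP(uv)$ is $2$ or $0$ according to whether the letter $v$ is in $P$ or not. So $P$ and $Q$ contain the same letters of split vertices. If $y\neq y'$ are unsplit, then $\ell_\WP(yy')$ is $2$ or $0$ according to whether $\WP$ separates them or not. So if $\WP$ and $\WQ$ are not parallel, then unsplit vertices exist, and each lies in exactly one of $P$ and $Q$.

By symmetry we may assume that an unsplit vertex $y$ lies in $P$. If an unsplit $y'$ lies in $P^*$, then $\ell_\WP(uyy')=1$ and $\ell_\WQ(uyy')=3$. If $x\in P$ is a letter of a split vertex other than $u$, then $\ell_\WP(uyx\inv)=0$ and $\ell_\WQ(uyx\inv)=2$. So neither situation occurs. It follows that $u\inv$ is the only letter of $S^\perp$ in $P^*$, and $u$ is the only one in $Q$.
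\end{proof}

Let $X=\Sal^{\Pi_0}$. Let $\cF_X$ be the flag complex whose vertices are the \GW-partitions outside $\Pi_0$ that are compatible with $\Pi_0$, with edges given by compatibility. By Theorem~\ref{spine} its simplices, including the empty one, correspond to the vertices $Y\geq X$ of $K_\Gamma$. The {\em height} of a vertex of $\cF_X$ is the number of elements in its link $S$. A vertex is {\em new} if it is not parallel to any member of $\widehat\Pi_0$.

\begin{lem}\label{intrinsic} Suppose $g\in\UG$ sends $X=\Sal^{\Pi_0}$ to $X'=\Sal^{\Pi_0'}$. Then the induced isomorphism $\cF_X\to\cF_{X'}$ preserves heights, the set of new vertices, and parallelism of new vertices.
\end{lem}

\begin{proof} Each vertex of $K_\Gamma$ determines the multiset of the functions $\ell_H$ of its hyperplanes, and $g$ acts on these functions by composition with $g\inv$. For a vertex $\WQ$ of $\cF_X$, the function $\ell_\WQ$ is the difference of the multisets of $\Sal^{\Pi_0\cup\{\WQ\}}$ and $X$. So $\ell_{g\WQ}=\ell_\WQ\circ g\inv$.

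By Lemma~\ref{invariant} there is a graph automorphism $\gamma$ such that $g$ sends each $A_{S^\perp}$ to a conjugate of $A_{\gamma(S)^\perp}$. By Lemma~\ref{lengths}(1), $g$ transforms the links of vertices of $\cF_X$, and of hyperplanes of $X$, by $\gamma$. In particular it preserves heights.

Let $\WQ$ have link $S$. By Lemma~\ref{lengths}(2), $\WQ$ fails to be new exactly when $\ell_\WQ$ agrees on $A_{S^\perp}$ with the function of a hyperplane of $X$ with link $S$. Two new vertices with link $S$ are parallel exactly when their functions agree on $A_{S^\perp}$. Both conditions are preserved by $g$.
\end{proof}

\subsection{Unavoidable partitions}

We continue to write $X=\Sal^{\Pi_0}$. For a simplex $\sigma$ of $\cF_X$, let $\sigma_h$, $\sigma_{>h}$ and $\sigma_{\leq h}$ denote its sets of vertices of the indicated heights. Let $\cF_h(\sigma)$ be the subcomplex spanned by the vertices of height at most $h$ that are compatible with $\sigma_{>h}$.

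\begin{definition} A new vertex $\WQ$ of $\cF_h(\sigma)$ of height $h$ is {\em unavoidable} if every simplex of $\cF_h(\sigma)$ is compatible with some vertex of $\cF_h(\sigma)$ parallel to $\WQ$. Let $\cV_h(\sigma)$ be the set of unavoidable vertices.
\end{definition}

The set $\cV_h(\sigma)$ depends only on $h$ and $\sigma_{>h}$, and it is a union of parallelism classes of vertices of $\cF_h(\sigma)$.

\begin{lem}\label{exists} If $\sigma$ has more than $d(\Gamma)$ vertices, then $\cV_h(\sigma)\neq\emptyset$ for some $h$.
\end{lem}

\begin{proof} Put $\Pi=\Pi_0\cup\sigma$. Theorem~\ref{count} gives $s(\Pi)>|\Pi_0|$. Since no trivial partition has a stem as its trace, there is a new $\WQ\in\sigma$ whose trace is a stem $\Sigma_C$ of $\Pi$. Let $S$ be its link and $h=|S|$. We show that $\WQ\in\cV_h(\sigma)$.

Let $\rho$ be a simplex of $\cF_h(\sigma)$, and put $\Pi'=\Pi_0\cup\sigma_{>h}\cup\rho$. Partitions based in $C\cap S^\perp$ have height greater than $h$, so $\Pi$ and $\Pi'$ contain the same ones. Suppose $\WP\in\Pi'$ has a base $n$ in $C$, not necessarily in $S^\perp$. Each $S$-block other than $C$ misses $st(n)$, so lies in a side of $\WP$. Let $P$ be the side not containing $C_S$. It misses $S^\pm$, because every vertex of $S$ has a neighbour in $C_S$. If $n\notin S^\perp$, then $P$ contains no letter of $S^\perp$, by Lemma~\ref{blocks}(2).

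Let $Q'$ be the union of $C$ and all these sides $P$. Then $Q'$ is a union of $S$-blocks whose set of inner blocks is $\Sigma_C$. So it is a side of a partition $\WQ'$ parallel to $\WQ$.

Let $\WR\in\Pi'$ have base $x$. If $x\in S$, then $\WR$ is adjacent to $\WQ'$. If $x\in C$, then a side of $\WR$ lies in $Q'$. Otherwise $C$ lies in a side $R^*$ of $\WR$. By Lemma~\ref{nest}(2), $R$ is then contained in or disjoint from each of the sides $P$ above, so it is contained in or disjoint from $Q'$. Thus $\WQ'$ is compatible with $\Pi'$. Being parallel to a new vertex, it is non-trivial and not in $\Pi_0$. So it is a vertex of $\cF_h(\sigma)$ compatible with $\rho$.
\end{proof}

\begin{lem}\label{cone} Suppose $\cV_h(\sigma)\neq\emptyset$. Let $\rho$ be a simplex of $\cF_h(\sigma)$, and let $\cV$ be the set of members of $\cV_h(\sigma)$ compatible with $\rho$. Then some member of $\cV$ is compatible with all members of $\cV$.
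\end{lem}

\begin{proof} The set $\cV$ is non-empty by the definition of unavoidable. Choose $\WQ\in\cV$ with a side $Q$ which has as few letters as possible among all sides of members of $\cV$. Suppose that $\WR\in\cV$ is not compatible with $\WQ$. Let $u$ and $n$ be bases of $\WQ$ and $\WR$; they are not adjacent.

We first find sides $Q^\circ$ and $R^\circ$ such that $Q^\circ\setminus R^\circ$ is a side of a partition $\WQ_1$ parallel to $\WQ$, and $R^\circ\setminus Q^\circ$ is a side of a partition $\WR_1$ parallel to $\WR$. If $lk(u)=lk(n)$, then $\WR$ is compatible with a partition parallel to $\WQ$. So we can choose $Q^\circ$ and $R^\circ$ with no inner block in common, and these have the required property.

If $lk(u)\neq lk(n)$, then neither link contains the other, since they have the same size. Using Lemma~\ref{blocks}(2), let $R^\circ$ be the side containing no letter of $lk(u)^\perp$, and $Q^\circ$ the side containing no letter of $lk(n)^\perp$. Each $lk(u)$-block in $Q^\circ$ misses $st(n)$, so lies in a side of $\WR$. Hence $Q^\circ\setminus R^\circ$ is a union of $lk(u)$-blocks, with the same inner blocks as $Q^\circ$. The same argument applies to $R^\circ\setminus Q^\circ$.

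In both cases $R^\circ$ misses $lk(u)^\pm$, and each side of $\WQ$ meets each side of $\WR$. So if $Q=Q^\circ$ then $Q^\circ\setminus R^\circ\subsetneq Q$, and otherwise $R^\circ\setminus Q^\circ\subsetneq Q$. We will therefore have a contradiction once we show that $\WQ_1,\WR_1\in\cV$. As they are parallel to members of $\cV$, it suffices to show that they are compatible with every partition $\WP$ that is compatible with both $\WQ$ and $\WR$.

By symmetry we consider only $\WQ_1$. We may assume that a base $x$ of $\WP$ is not adjacent to $u$. If $x$ is adjacent to $n$, then the links of $u$ and $n$ differ, and $x$ lies in the same $lk(u)$-block as $n$. This block is outside $Q^\circ$. By Lemma~\ref{nest}(2), $Q^\circ$ lies in a side of $\WP$, and hence so does $Q^\circ\setminus R^\circ$.

If $x$ is not adjacent to $n$, then by Lemma~\ref{nest}(1) some side $P$ of $\WP$ lies in a side of $\WQ$, and some side $P'$ lies in a side of $\WR$. If $P'=P^*$, then a side of $\WQ$ lies in $P^*$ and a side of $\WR$ lies in $P$, making $\WQ$ and $\WR$ compatible. So $P'=P$, and $P$ is contained in or disjoint from $Q^\circ\setminus R^\circ$.
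\end{proof}

Call $\sigma$ {\em reducible} if some $\cV_h(\sigma)$ is non-empty, and in that case let $h=h(\sigma)$ be the largest such height. Put $\rho(\sigma)=\sigma_{\leq h}\setminus\cV_h(\sigma)$. Apply Lemma~\ref{cone} with $\rho=\rho(\sigma)$, and let $Z=Z(\sigma)$ be the non-empty set of all members of $\cV$ that are compatible with all of $\cV$. Then $\sigma\cup Z$ is a simplex. All simplices in the interval
\[[\sigma]=\{\sigma':\sigma\setminus Z\subseteq\sigma'\subseteq\sigma\cup Z\}\]
are reducible, with the same $h$, $\rho$ and $Z$ as $\sigma$. So the sequence
\[f(\sigma)=\bigl(|\sigma_{|V|}|,\ |\sigma_{|V|-1}|,\ \ldots,\ |\sigma_{h+1}|,\ |\rho(\sigma)|,\ |\sigma\setminus Z|\bigr)\]
is constant on $[\sigma]$. We pad these sequences with zeros on the right and order them lexicographically.

\begin{lem}\label{descent} If $\sigma'\subseteq\sigma$ are both reducible and $\sigma'\notin[\sigma]$, then $f(\sigma')<f(\sigma)$.
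\end{lem}

\begin{proof} Put $h=h(\sigma)$. Suppose $\sigma'_{>h}\neq\sigma_{>h}$, and let $j>h$ be the largest height at which they differ. For $i\geq j$ we have $\cV_i(\sigma')=\cV_i(\sigma)=\emptyset$, so $h(\sigma')<j$. The sequences first differ in the entry $|\sigma'_j|<|\sigma_j|$.

Otherwise $h(\sigma')=h$ and $\rho(\sigma')\subseteq\rho(\sigma)$. If this inclusion is strict we are done. If not, then $Z(\sigma')=Z(\sigma)=Z$ and $\sigma'\setminus Z\subsetneq\sigma\setminus Z$.
\end{proof}

\subsection{The retraction}

We now pair off simplices of $K_\Gamma$, in the manner of discrete Morse theory \cite{For}.

\begin{thm}\label{collapse} For every graph $\Gamma$, there is a $\UG$-equivariant deformation retraction of $K_\Gamma$ onto a subcomplex of dimension $M(L)$.
\end{thm}

\begin{proof} By Theorem~\ref{spine} and Lemma~\ref{intrinsic}, the complex $\cF_X$, its reducible simplices, and the data $Z$ and $f$ are defined for every vertex $X$ of $K_\Gamma$, and are preserved by $\UG$. A $k$-simplex $\alpha$ of $K_\Gamma$ consists of its least vertex $X$ together with a chain
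\[\emptyset=\sigma^0\subsetneq\sigma^1\subsetneq\cdots\subsetneq\sigma^k\]
of simplices of $\cF_X$.

Suppose that $\sigma^k$ is reducible; by Lemma~\ref{exists} this holds whenever $k>d(\Gamma)$. Put $Z=Z(\sigma^k)$, and let $i\geq0$ be the last index with $Z\not\subseteq\sigma^i$. Call $\alpha$ {\em upper} if $\sigma^i\cup Z$ occurs in the chain, necessarily as $\sigma^{i+1}$, and {\em lower} if it does not. Inserting or deleting $\sigma^i\cup Z$ does not change $X$, the interval containing the last term, or $i$. So it pairs each lower simplex with an upper simplex of one more dimension, and this is an equivariant bijection. Define
\[\Phi(\alpha)=\bigl(-\#\{\text{hyperplanes of }X\},\ f(\sigma^k),\ i\bigr),\]
ordered lexicographically. The function $\Phi$ is invariant and takes finitely many values.

Let $\alpha$ be lower, with partner $\beta$, and let $\alpha'\neq\alpha$ be another lower face of $\beta$ of codimension one. We claim that $\Phi(\alpha')<\Phi(\alpha)$. If $\alpha'$ omits the vertex $X$, the first entry of $\Phi$ drops. If it keeps $X$ but its last term leaves the interval $[\sigma^k]$, the second entry drops by Lemma~\ref{descent}. Otherwise $\alpha'$ has the same set $Z$ as $\alpha$. Since it is lower, it omits $\sigma^i$ or $\sigma^i\cup Z$. Since $\alpha'\neq\alpha$ it omits $\sigma^i$, so the third entry drops. This proves the claim.

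For $k=\dim K_\Gamma,\ldots,d(\Gamma)+1$ in turn, we remove the upper $k$-simplices together with their partners, in order of decreasing $\Phi$. At the start of stage $k$ the remaining complex has dimension at most $k$. All of its $k$-simplices are upper, since the lower ones were removed at the previous stage, and it contains every $(k-1)$-simplex of $K_\Gamma$. By the claim, when the turn of a lower $(k-1)$-simplex comes, its partner is the only remaining $k$-simplex containing it. So all pairs with a given value of $\Phi$ can be removed simultaneously by elementary collapses, and this is an equivariant deformation retraction.

We end with an invariant subcomplex of dimension at most $d(\Gamma)$, which equals $M(L)$ by Corollary~\ref{principal}. It is contractible, and by Proposition~\ref{subgroup} the group $\Z^{d(\Gamma)}$ acts on it freely. So its dimension is exactly $d(\Gamma)$.
\end{proof}

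\section{Virtual cohomological dimension}\label{VCD}

\subsection{The untwisted group}

\begin{thm}\label{main} For every graph $\Gamma$, we have $\vcd(\UG)=M(L)=d(\Gamma)$.
\end{thm}

\begin{proof} The second equality is Corollary~\ref{principal}. Proposition~\ref{subgroup} gives $\vcd(\UG)\geq d(\Gamma)$. The proper action on the contractible complex of Theorem~\ref{collapse} gives the reverse inequality.
\end{proof}

The following was proved in \cite[Theorem 4.28]{MV} for subgroups generated by $\Gamma$-Whitehead automorphisms.

\begin{cor} The largest rank of a free abelian subgroup of $\UG$ is $M(L)$. \qed
\end{cor}

\subsection{The full outer automorphism group}

Let $\cG$ and $\cH$ be collections of special subgroups. The {\em relative group} $Out^0(\AG;\cG,\cH^t)$ consists of the elements of $Out^0(\AG)$ that preserve each member of $\cG$ and have, for each member of $\cH$, a representative fixing it pointwise. We use the following results.

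\begin{thm}[Day--Wade \cite{DW}, Day--Sale--Wade \cite{DSW}]\label{rorg} Let $G$ be a relative group.
\begin{enumerate}
\item $G$ is generated by the inversions, transvections and partial conjugations it contains. Write $v\leq_G w$ if $v=w$ or $G$ contains the transvection $v\mapsto vw$. This relation is transitive.
\item If $G$ preserves a proper special subgroup $A_\Delta$, then the kernel $G'$ and the image $G''$ of the restriction map $G\to Out(A_\Delta)$ are relative groups, for $\AG$ and $A_\Delta$ respectively.
\item In the situation of (2), $\vcd(G)=\vcd(G')+\vcd(G'')$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are Theorems D and E of \cite{DW}; see also \cite[Section 2.2]{DSW}. For (3), relative groups have finite-index subgroups with finite classifying spaces \cite{DW}. The proof of \cite[Theorem B]{DSW} shows that these subgroups have the same cohomological dimension over $\mathbb Q$ as over $\Z$. Dimension is additive for extensions of such groups \cite[Proposition 2.2]{DSW}.

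By the {\em matrix} of an outer automorphism we mean its action on the abelianization. Its $(v,w)$-entry is the coefficient of $w$ in the image of $v$. By Theorem~\ref{rorg}(1), the matrices of $G$ are supported on the relation $\leq_G$.

\begin{lem}\label{matrix} An element of $Out^0(\AG)$ lies in $U^0$ if and only if its $(v,w)$-entry vanishes whenever $v$ and $w$ are adjacent. If $G$ is a relative group, then so is $G\cap U^0$.
\end{lem}

\begin{proof} The matrices of $Out^0(\AG)$ are supported on the relation $lk(v)\subseteq st(w)$. So the condition says that the matrix is supported on the preorder $lk(v)\subseteq lk(w)$. The invertible integer matrices with this support form a block triangular group, generated by the matrices of inversions and folds.

It remains to see that elements with trivial matrix lie in $U^0$. By \cite{Day}, they are products of partial conjugations and maps $v\mapsto v[x,y]$, where $x,y\neq v$ do not commute and $lk(v)\subseteq st(x)\cap st(y)$. Neither $x$ nor $y$ can be adjacent to $v$, so such a map is a product of folds.

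For the last statement, add all the subgroups $A_{S^\perp}$ to $\cG$. By Lemma~\ref{invariant}, the resulting relative group contains $G\cap U^0$ and contains no twists. By Theorem~\ref{rorg}(1) it equals $G\cap U^0$.
\end{proof}

For a relative group $G$, let $t(G)$ be the number of edges $\{u,w\}$ such that $G$ contains $\tau_{uw}$ or $\tau_{wu}$. Thus $t(Out^0(\AG))=t(\Gamma)$.

\begin{prop}\label{twistupper} Every relative group $G$ satisfies $\vcd(G)\leq\vcd(G\cap U^0)+t(G)$.
\end{prop}

\begin{proof} We induct on $|V|+t(G)$. Let $V_0$ be the set of central vertices.

Suppose first that $w\in V_0$ for every twist $\tau_{uw}\in G$. Consider the map $G\to Out(A_{V\setminus V_0})$ obtained by killing the centre. It kills the twists in $G$ and the inversions of central vertices. The remaining generators of $G$ fix $V_0$ and map $A_{V\setminus V_0}$ to itself. So they generate a subgroup of $G\cap U^0$ which maps isomorphically onto the image.

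An element of the kernel is determined by its matrix. This matrix differs from the identity only in entries $(u,w)$ with $u\leq_G w$ and $w\in V_0$. So the kernel lies in a block triangular group with one diagonal block $GL(n_i,\Z)$ for each equivalence class of $\leq_G$ in $V_0$. Its unipotent part has one coordinate for each strict relation $u<_G w$ with $w\in V_0$. Since $\vcd(GL(n,\Z))=\binom n2$ by \cite{BS}, the kernel has $\vcd$ at most $t(G)$. The inequality follows by subadditivity.

Now suppose $\tau_{uw}\in G$ with $w\notin V_0$, and put $\Delta=st(w)$. We check that $Out^0(\AG)$ preserves $A_\Delta$. For $x\notin\Delta$ the set $\Delta\setminus st(x)$ is connected, which deals with partial conjugations. Consider a transvection multiplying $v\in\Delta$ by $x$. If $v\neq w$ then $w\in lk(v)\subseteq st(x)$. If $v=w$ then $u\in st(x)$, so $x\in st(u)\subseteq st(w)$. In both cases $x\in\Delta$.

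Let $G'$ and $G''$ be the kernel and image of restriction to $A_\Delta$. A twist in $G'$ moves a vertex outside $\Delta$, so $t(G')<t(G)$. If $\tau_{xy}\in G''$, then some element of $G$ has non-zero $(x,y)$-entry, so $\tau_{xy}\in G$. Hence $t(G')+t(G'')\leq t(G)$.

The restriction map on $G\cap U^0$ has kernel $G'\cap U^0$. We claim that its image contains $G''\cap U^0(A_\Delta)$. Inversions and transvections that move a vertex outside $\Delta$ restrict trivially. So each element of $G''$ lifts to a product of the other generators of $G$, and such a product fixes the vertices outside $\Delta$ in the abelianization. By Lemma~\ref{matrix}, this lift is in $U^0$ if the given element is in $U^0(A_\Delta)$, proving the claim.

Applying Theorem~\ref{rorg}(3) to $G$ and to $G\cap U^0$, and using induction, we get
\begin{align*}
\vcd(G)=\vcd(G')+\vcd(G'')&\leq\vcd(G'\cap U^0)+\vcd(G''\cap U^0(A_\Delta))+t(G)\\
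&\leq\vcd(G\cap U^0)+t(G).\qedhere
\end{align*}
\end{proof}

For the lower bound we enlarge the group $D$ of Section~\ref{abelian}. Totally order $V$ so that $u<w$ whenever $st(u)\subsetneq st(w)$. Write $u\prec w$ if $u<w$ and $st(u)\subseteq st(w)$. This is a transitive relation which holds for exactly $t(\Gamma)$ pairs.

If $u\prec w$ then $w\in L_0$. Indeed, if $lk(x)\supseteq lk(w)$ then $x\in st(u)\subseteq st(w)$, which forces $x=w$. The next lemma uses the exchange idea of \cite[Corollary 4.29]{MV}.

\begin{lem}\label{exchange} If $m,w\in L_0$ and $m\prec w$, then the restriction of $\pi_m$ to $V^\pm\setminus st(w)^\pm$ factors through $\pi_w$.
\end{lem}

\begin{proof} The restriction is constant on $lk(w)$-blocks, since $st(m)\subseteq st(w)$. Replace $\pi_w$ by the pair $(\pi_w,\pi_m)$. We claim that Lemma~\ref{consistent} still holds. Let $n\in L_0\setminus st(w)$. Then $n\notin st(m)$, and $\pi_n(m)=\pi_n(w)$ because $m$ and $w$ are adjacent. So if $x$ is outside $st(w)^\pm\cup st(n)^\pm$ and $\pi_n(x)\neq\pi_n(w)$, then both $\pi_w(x)=\pi_w(n)$ and $\pi_m(x)=\pi_m(n)$, as claimed.

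If $(\pi_w,\pi_m)$ took more values than $\pi_w$, the proof of Proposition~\ref{lower} would now give $M(L)>d(\Gamma)$. This contradicts Corollary~\ref{principal}.
\end{proof}

\begin{prop}\label{nilpotent} The group $N$ generated by $D$ and the twists $\tau_{uw}$ with $u\prec w$ is nilpotent, of Hirsch length at least $d(\Gamma)+t(\Gamma)$.
\end{prop}

\begin{proof} We compute commutators of generators. The twist $\tau_{uw}$ commutes with $\phi_{m,a}$ if $m\neq u$. Indeed, either $m\in st(w)$, so that $m$ commutes with $w$ and $\phi_{m,a}$ fixes $w$, or else $\phi_{m,a}$ conjugates $u$ and $w$ by the same power of $m$.

Two of our twists commute unless they have the form $\tau_{um}$ and $\tau_{mw}$ with $u\prec m\prec w$. In that case their commutator is $\tau_{uw}^{\pm1}$.

Finally, let $m\prec w$ with $m\in L_0$, and let $a$ factor through $\pi_m$. Conjugating $\phi_{m,a}$ by $\tau_{mw}$ replaces the multiplier $m$ by $mw$. This multiplies $\phi_{m,a}$ by
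\[\phi_{w,a'}\prod_{v\in st(w)\setminus st(m)}\tau_{vw}^{\,a(v\inv)-a(v)},\]
where $a'$ is the restriction of $a$ and factors with exponent zero are omitted. By Lemma~\ref{exchange}, $\phi_{w,a'}$ represents an element of $D_w$. If $v$ has non-zero exponent, then $v\notin L_0$ and $lk(v)\subseteq lk(m)$. Since $v$ is adjacent to $w$ but not to $m$, we have $st(v)\subsetneq st(w)$, so $v\prec w$. Conjugating by $\tau_{mw}\inv$ gives the inverse correction.

List the generators as follows. Run through $w\in L_0$ in decreasing order. For each $w$, list first $D_w$, then the $\tau_{uw}$ with $u\notin L_0$, and then the $\tau_{mw}$ with $m\in L_0$ in increasing order. By the calculations above, the commutator of two generators or their inverses is a product of generators listed before both of them. So the initial segments of the list generate a central series, and $N$ is nilpotent.

The twists $\tau_{uw}$ with $u\prec w$ generate a subgroup $T$. Its elements send each $u$ into the abelian group generated by $u$ and the $w\succ u$, so they are determined by their matrices. These matrices form the unitriangular group supported on $\prec$, which has Hirsch length $t(\Gamma)$. By Lemma~\ref{matrix}, $D\cap T$ is trivial. So $D$ and $T$ span subalgebras with zero intersection in the rational Mal'cev Lie algebra of $N$. The dimension of this algebra is the Hirsch length of $N$, which is therefore at least $d(\Gamma)+t(\Gamma)$.
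\end{proof}

\begin{thm}\label{full} For every graph $\Gamma$, we have $\vcd(Out(\AG))=d(\Gamma)+t(\Gamma)$. This number is the Hirsch length of a finitely generated nilpotent subgroup of $Out^0(\AG)$.
\end{thm}

\begin{proof} The upper bound follows from Proposition~\ref{twistupper} and Theorem~\ref{main}. The $\vcd$ of a finitely generated nilpotent group is its Hirsch length, so Proposition~\ref{nilpotent} gives the rest.
\end{proof}

\subsection{Relative groups}

We pass to relative groups by adding cone vertices to $\Gamma$, a device taken from \cite{DW}.

\begin{cor}\label{relative} Every relative group $G=Out^0(\AG;\cG,\cH^t)$ contains a finitely generated nilpotent subgroup of Hirsch length $\vcd(G)$.
\end{cor}

\begin{proof} This property passes from a relative group to the kernel and the image of a restriction map. Indeed, Hirsch length is additive and is bounded by the $\vcd$, so this follows from Theorem~\ref{rorg}(3). Now $G$ is obtained from $Out^0(\AG;\cG\cup\cH)$ by taking successive kernels of restriction maps. So we may assume $\cH=\emptyset$.

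Form a graph $\widehat\Gamma$ by adding to $\Gamma$ two vertices $c,c'$ with link $V$, and a vertex $c_\Delta$ with link $\Delta$ for each $A_\Delta\in\cG$. No added vertex has both $c$ and $c'$ in its star, so no transvection multiplies a vertex of $\Gamma$ by an added vertex. If $x$ is an added vertex, then $V\setminus st(x)$ is empty or is joined to $c$ outside $st(x)$. So partial conjugations by $x$ act on $\AG$ trivially or by conjugation. Hence $Out^0(A_{\widehat\Gamma})$ preserves $\AG$.

A transvection $v\mapsto vw$ of $\AG$ is defined on $A_{\widehat\Gamma}$ exactly when every $A_\Delta\in\cG$ containing $v$ contains $w$. For $m\in V$, the components of $\widehat\Gamma-st(m)$ meet $V$ in the sets obtained from the components of $\Gamma-st(m)$ by merging those that meet a common $\Delta$ with $m\notin\Delta$. These are exactly the conditions for a transvection or partial conjugation to lie in $G$ \cite[Section 2.2]{DSW}. By Theorem~\ref{rorg}(1), $G$ is the image of the restriction map on $Out^0(A_{\widehat\Gamma})$. The result follows from Theorem~\ref{full} for $\widehat\Gamma$.
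\end{proof}

\section{Examples}\label{examples}

We finish by comparing the formula with some known values.

\begin{example} Let $\Gamma$ have $n\geq2$ vertices and no edges. Then $\cS=\{\emptyset\}$, $k(\emptyset)=2n$ and $p=1$, so $d(\Gamma)=2n-3$. If $\Gamma$ is complete, then every $b(S)$ is zero and $p=z=n$. So $d(\Gamma)=0$ and $t(\Gamma)=\binom n2$. These are the dimensions of $Out(F_n)$ and $GL(n,\Z)$.
\end{example}

\begin{example} Let $\Gamma$ be a tree of diameter at least $3$, with $e$ edges and $l$ leaves. The elements of $\cS$ are $\emptyset$, and the sets $\{v\}$ and $lk(v)$ for the $e+1-l$ interior vertices $v$. We have $b(\emptyset)=b(lk(v))=0$ and $p=e+1-l$.

If $v$ has valence $\delta$ and is adjacent to $\lambda$ leaves, then $k(\{v\})=\delta+\lambda$ and $\{v\}$ has $\delta-\lambda$ hubs. So $b(\{v\})=2\delta-2$. Summing gives
\[\vcd(\UG)=2(2e-l)-3(e+1-l)=e+l-3.\]
For the trees in \cite[Examples 6.3 and 6.4]{MV} this gives $8$ and $5$, whereas the spines have dimensions $10$ and $6$. Since $t(\Gamma)=l$, we also recover the formula $\vcd(Out(\AG))=e+2l-3$ of \cite{BCV}.
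\end{example}

\begin{example} Let $\AG=\Z^{n_1}*\cdots*\Z^{n_q}*F_r$, with $n_1\geq\cdots\geq n_q\geq2$, $q\geq1$ and $q+r\geq2$. Then $k(\emptyset)=q+2r$, and the hubs of $\emptyset$ are the $q$ cliques. So $b(\emptyset)=(q+2r-2)n_1+\sum n_i$. Every other $b(S)$ vanishes, and $p=\sum n_i$. Hence
\[\vcd(\UG)=(q+2r-2)\,n_1,\]
in agreement with \cite[Theorem A]{DSW}. The twists add $\sum\binom{n_i}2$.
\end{example}

\end{document}
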